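# Hamiltonian reduction of positive symplectic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group acting linearly on a symplectic vector space $V$, with moment map $\mu$. We call $V$ positive if, for every non-trivial cocharacter, the sum of the absolute values of its weights on $V$ is more than twice the corresponding sum for $\mathfrak g$. These are the "good or ugly" gauge theories of Gaiotto and Witten. We prove that the moment map of a positive representation is flat, so that $\mu^{-1}(0)$ is a complete intersection. We also prove that the scheme $\mu^{-1}(0)/\!/G$ is reduced and normal, with symplectic singularities. No polarization of $V$ and no classification is used.

## 1. Introduction

Let $(V,\omega)$ be a finite dimensional complex symplectic vector space, and let $G\to Sp(V)$ be a representation of a reductive group, not necessarily connected. Its *moment map* is
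$$\mu:V\to\mathfrak g^*,\qquad \langle\mu(v),\xi\rangle=\tfrac12\,\omega(\xi v,v).$$
We study the zero fiber and the *Hamiltonian reduction*
$$M:=\mu^{-1}(0),\qquad Y:=\operatorname{Spec}\mathcal O(M)^G .$$
Both carry their natural scheme structure, and $\mathcal O(Y)$ is a graded Poisson algebra. In general $M$ has excess dimension, and $Y$ can be reducible or non-reduced.

Given a cocharacter $\lambda$ of $G$ and a $G$-module $E$, write $|\lambda|_E$ for the sum of the absolute values of the weights of $\lambda$ on $E$, counted with multiplicity.

**Definition:** The symplectic representation $V$ is *positive* if $|\lambda|_V>2|\lambda|_{\mathfrak g}$ for every non-trivial cocharacter $\lambda$.

The condition comes from three-dimensional gauge theory. There $Y$ is the Higgs branch, and $\frac14|\lambda|_V-\frac12|\lambda|_{\mathfrak g}$ is the dimension of the monopole operator of charge $\lambda$. The positive representations are the theories which Gaiotto and Witten [GW] call good or ugly. Their Higgs branches are commonly computed as if $M$ were a complete intersection and $Y$ were reduced. The relation between positivity and the complete intersection property was taken up by Nakajima [Na1], [Na2]. As far as we know, the following question has remained open.

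*If $V$ is positive, is $M$ a complete intersection, and is $Y$ a normal variety?*

Two classes of representations have been studied in depth. The first comes from quivers. Crawley-Boevey gave a criterion for the flatness of $\mu$ [CB1] and proved that $Y_{\rm red}$ is normal [CB2]. Bellamy and Schedler [BS] showed that it has symplectic singularities. These proofs rest on the root system of the quiver. Some relatives of quiver representations have been treated individually, for example in [Ch] and [Lo2].

The second class consists of the representations $N\oplus N^*$ with $N$ sufficiently large. Herbig, Schwarz and Seaton [HSS1], [HSS2] proved that $Y$ then has symplectic singularities. Apart from special groups, their hypotheses force $M$ itself to be normal. For a positive representation, however, $M$ may be reducible, or irreducible and non-normal, and $V$ need not have an invariant Lagrangian subspace.

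In this paper we answer the question affirmatively for all $G$ and $V$.

One step of the proof uses the algorithm from Knop's classification of multiplicity free symplectic representations [Kn1]. He simplifies a representation by repeatedly deleting roots together with matching weights. The difference between the number of weights and the number of roots is conserved, so it can be read off from a terminal representation. This is how he obtains his bound on $\dim V$.

First we run Knop's algorithm and follow $|\lambda|_V-|\lambda|_{\mathfrak g}$. This shows that the generic orbits of a positive representation are closed and have finite isotropy. Then we run a second reduction, by symplectic slices, in which each deleted direction of $\mathfrak g$ is matched by two directions of $V$. It conserves both $|\lambda|_V-2|\lambda|_{\mathfrak g}$ and $\dim V-2\dim G$.

The terminal representations of the second reduction cannot be recognized by inspection. To handle them, we observe that positivity is just the condition under which a theorem of Van den Bergh [VdB] applies to every term of the invariant Koszul complex of $\mu$. A comparison of degrees then forces $\dim V=2\dim G$.

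## 2. Statement of the results

We first fix some terminology.

**Definition:** A normal Poisson variety $Z$ is *symplectic* if its bracket is non-degenerate on the smooth locus and the resulting 2-form extends regularly to a resolution of $Z$.

This notion is due to Beauville. We use three facts about it.

- **(S1)** Symplectic varieties are Gorenstein and have rational singularities [Be, 1.3].
- **(S2)** The quotient of a symplectic variety by a finite group of Poisson automorphisms is symplectic [Be, 2.4].
- **(S3)** A Gorenstein variety with rational singularities whose smooth locus carries a symplectic form is symplectic [Nam, Thm. 6].

**2.1. Theorem.** *Let $V$ be a positive symplectic representation of a reductive group $G$.*

*a) We have $\dim V\ge2\dim G$, and $\mu$ is flat. In particular, $M$ is a complete intersection of dimension $\dim V-\dim G$.*

*b) The scheme $Y$ is reduced, irreducible and normal. It is a symplectic variety of dimension $\dim V-2\dim G$.*

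The proofs of this theorem and of its two corollaries are given in section 4. Let $\mathcal W(V)$ be the Weyl algebra, filtered with $V$ in degree 1, and let $\tilde\rho:\mathfrak g\to\mathcal W(V)$ be the quadratic lift of the action.

**2.2. Corollary.** *Let $V$ be positive.*

*a) If $K\subseteq G$ is a maximal compact subgroup with Haar measure of mass 1, then*
$$\sum_m\dim\mathcal O(Y)_m\,t^m=\int_K\frac{\det_{\mathfrak g}(1-t^2k)}{\det_V(1-tk)}\,dk\qquad(|t|<1).$$

*b) Let $c\in(\mathfrak g^*)^G$, and let $J_c$ be the left ideal generated by the elements $\tilde\rho(\xi)-c(\xi)$. Then $\operatorname{gr}(\mathcal W(V)/J_c)^G=\mathcal O(Y)$. In particular, $(\mathcal W(V)/J_c)^G$ is a Noetherian domain.*

There is also a non-linear version.

**2.3. Corollary.** *Let $X$ be a smooth affine Hamiltonian variety for a connected reductive group $G$, with moment map $\mu$. Assume that $|\lambda|_{T_xX}>2|\lambda|_{\mathfrak g}$ whenever $x\in\mu^{-1}(0)$ has a closed orbit and $\lambda$ is a non-trivial cocharacter of $G_x$. Then $\mu$ is flat along $\mu^{-1}(0)$, and every connected component of the scheme $\mu^{-1}(0)/\!/G$ is a symplectic variety.*

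One may take for $X$ the non-vanishing locus of a semi-invariant on a positive representation, and one may translate $\mu$ by an element of $(\mathfrak g^*)^G$. So the corollary covers the reductions of a positive representation at all central levels and for all stability parameters.

Table 1 lists some examples. In $\langle2\rangle$ and $\langle3\rangle$ the space $\mathbb C^m$ is orthogonal, and in $\langle4\rangle$ the module $U$ is symplectic.

**Table 1:** Some positive representations

| | $G$ | $V$ | positive when | $\dim Y$ |
|---|---|---|---|---|
| $\langle1\rangle$ | $GL_k$ | $T^*(\mathbb C^k\otimes\mathbb C^m)$ | $m\ge2k-1$ | $2k(m-k)$ |
| $\langle2\rangle$ | $Sp_{2k}$ | $\mathbb C^{2k}\otimes\mathbb C^m$ | $m\ge4k+1$ | $2k(m-2k-1)$ |
| $\langle3\rangle$ | $Sp_{2k}$ | $T^*(\wedge^2\mathbb C^{2k})\oplus(\mathbb C^{2k}\otimes\mathbb C^m)$ | $m\ge5$ | $2k(m-2)$ |
| $\langle4\rangle$ | any | $T^*\mathfrak g\oplus U$ | $G\to Sp(U)$ has finite kernel | $\dim U$ |
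| $\langle5\rangle$ | $SL_2$ | $S^5\mathbb C^2$ | always | $0$ |
| $\langle6\rangle$ | $SL_2\times SL_2$ | $S^3\mathbb C^2\otimes S^2\mathbb C^2$ | always | $0$ |

Entries $\langle1\rangle$ and $\langle2\rangle$ are classical, and $\langle3\rangle$ describes orthogonal instantons [Ch]. Entry $\langle4\rangle$ is the almost commuting scheme $[x,y]+\mu_U(u)=0$. It was treated by Gan and Ginzburg [GG] for $(GL_k,T^*\mathbb C^k)$, where $M$ has $k+1$ components, and by Losev [Lo2] for $(Sp_{2k},\mathbb C^{2k})$. Theorem 2.1 applies to every $G$ and every $U$ with finite kernel.

In $\langle5\rangle$, the set $M$ consists of the binary quintics with a root of multiplicity at least four. This is the cone over a tangent developable, which is not normal. So part b) of the theorem cannot be deduced from normality of $M$.

**Remark:** The inequality must be strict. For $V=T^*\mathfrak g$ with $\dim G>0$ we have $|\lambda|_V=2|\lambda|_{\mathfrak g}$, and $M$ is the commuting scheme, which has excess dimension. Equality also holds for $SL_2$ on $\mathbb C^2\otimes\mathbb C^4$, and there $Y$ has two components. On the other hand, flatness does not imply positivity. For $SL_2$ on $\mathbb C^2\otimes\mathbb C^3$ the moment map is flat, but $Y$ is a non-reduced point.

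## 3. The tool box

In this section $G$ is connected, with maximal torus $T$ and set of roots $\Delta$. Let $\Phi=\{\chi_1,\dots,\chi_n\}$ be the multiset of weights of $V$. We put
$$n=\dim V,\qquad p=\dim G,\qquad e=n-2p .$$
The functions $|\lambda|_V$ and $|\lambda|_{\mathfrak g}$ are linear on the cones of a rational fan. Hence a strict inequality between them which holds for all non-trivial cocharacters of $T$ holds for all non-zero real cocharacters.

We begin with Knop's reduction ([Kn1, §3], [Kn2]). A simple submodule $U\subseteq V$ is *singular* if $\omega|_U\neq0$ and $G$ maps onto $Sp(U)$.

**The algorithm:** *Choose a non-singular simple submodule of dimension greater than one, with highest weight vector $v$ of weight $\chi$. If there is none, stop. Otherwise put $P=\{\alpha\in\Delta\mid\langle\chi,\alpha^\vee\rangle>0\}$. For each $\alpha\in P$, delete $\pm\alpha$ from $\Delta$ and one copy of each of $\pm(\chi-\alpha)$ from $\Phi$. Then repeat.*

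We quote the following facts from [Kn1] and [Kn2].

1. The new pair $(\Delta,\Phi)$ belongs to a symplectic representation of a Levi subgroup, namely $(\mathfrak p_u^-v)^\perp\cap(\mathfrak p_uv^-)^\perp$. Here $\mathfrak p_u$ and $\mathfrak p_u^-$ are spanned by the root spaces for $P$ and $-P$, and $v^-$ is a lowest weight vector with $\omega(v^-,v)=1$. This representation contains $v$, which spans a one-dimensional submodule of it.
2. A step does not change the generic isotropy algebra, up to conjugacy.
3. The final representation, with data $(\Delta_0,\Phi_0)$, is a sum of one-dimensional modules and of pairwise non-isomorphic singular modules. The weights $\chi$ of the singular modules have multiplicity one and satisfy $2\chi\in\Delta_0$.
4. A generic fiber of $V\to V/\!/G$ has the form $G\times^L(A\times\mathbb C^{2m_1}\times\dots\times\mathbb C^{2m_s})$. Here $A$ is a torus, and the Levi subgroup $L$ acts through a surjection onto $A\times\prod_i Sp_{2m_i}$.

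Our first criterion follows from these facts. Inequalities of the same shape have been related to generic isotropy algebras by Benoist and Kobayashi [BK].

**[A]** *Assume $|\lambda|_V>|\lambda|_{\mathfrak g}$ for all $\lambda\ne0$. Then generic points of $V$ have closed orbits and finite isotropy groups. In particular, $\dim V/\!/G=n-p$.*

*Proof:* Let $\Phi_0^t$ be the set of weights of the one-dimensional summands of the final representation. A vector spanning a one-dimensional submodule is killed by all root vectors, so it is orthogonal to their images. By 1, it therefore survives all later steps. Thus every weight $\chi$ chosen during the algorithm lies in $\Phi_0^t$.

Let $\lambda$ be a cocharacter of $T$ on which $\Phi_0^t$ vanishes. In each step we have $|\langle\chi-\alpha,\lambda\rangle|=|\langle\alpha,\lambda\rangle|$, so the deleted weights and the deleted roots contribute equally. Therefore
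$$|\lambda|_V-|\lambda|_{\mathfrak g}=\sum_{\chi\in\Phi_0}|\langle\chi,\lambda\rangle|-\sum_{\alpha\in\Delta_0}|\langle\alpha,\lambda\rangle| .$$
The right side is $\le0$ by 3, so $\lambda=0$. Hence $\Phi_0^t$ spans the rational character space of $T$.

The elements of $\Phi_0^t$ are orthogonal to the coroots of $\Delta_0$, so $\Delta_0=\emptyset$. The final representation is thus a representation of $T$ with finite kernel. By 2, the generic isotropy group of $V$ is finite.

The isotropy groups of $Sp_{2m}$ on $\mathbb C^{2m}$ are infinite, so $s=0$ in 4. A generic fiber is then a single orbit, and this orbit is closed. ∎

The second reduction takes place inside the zero fiber. We state it for a smooth affine Hamiltonian $G$-variety $X$.

**[B]** *Let $x\in\mu^{-1}(0)$ have a closed orbit. Put $H=G_x$ and $S=(\mathfrak gx)^\perp/\mathfrak gx$. Then $S$ is a symplectic representation of the reductive group $H$, and for all cocharacters $\lambda$ of $H$,*
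$$\dim S-2\dim H=\dim X-2\dim G,\qquad |\lambda|_S-2|\lambda|_{\mathfrak h}=|\lambda|_{T_xX}-2|\lambda|_{\mathfrak g}.$$
*Near $x$, the scheme $\mu^{-1}(0)$ is analytically isomorphic to $G\times^H\mu_S^{-1}(0)$ near $[1,0]$. The germ of $\mu^{-1}(0)/\!/G$ at the image of $x$ is analytically isomorphic to the germ of $\mu_S^{-1}(0)/\!/H$ at $0$, compatibly with the Poisson brackets.*

*Proof:* The group $H$ is reductive by Matsushima's theorem. Since $\mu(x)=0$, the subspace $\mathfrak gx$ is isotropic. Hence $T_xX\cong S\oplus\mathfrak g/\mathfrak h\oplus(\mathfrak g/\mathfrak h)^*$ as an $H$-module, which gives both identities.

Choose an $H$-stable splitting $\mathfrak g^*=\mathfrak h^\perp\oplus\mathfrak h^*$. Losev's symplectic slice theorem [Lo1] identifies a saturated analytic neighborhood of $Gx$, as a Hamiltonian $G$-manifold, with a saturated neighborhood of the zero section in $G\times^H(\mathfrak h^\perp\oplus S)$. The moment map of the latter is $[g,(\eta,s)]\mapsto g\cdot(\eta+\mu_S(s))$. Its zero scheme is $G\times^H\mu_S^{-1}(0)$. Passing to invariants gives the last assertion. ∎

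Slices say nothing about the null cone $\mathcal N\subseteq V$. There we use a well-known estimate.

**[C]** *We have $\dim(M\cap\mathcal N)\le n/2$.*

*Proof:* Let $V_\lambda^+$ be the sum of the weight spaces on which a cocharacter $\lambda$ of $T$ is positive. It is isotropic, and only finitely many such subspaces occur. By the Hilbert–Mumford criterion, $M\cap\mathcal N$ is a finite union of sets $GZ$, with $Z$ a smooth irreducible locally closed subvariety of some $M\cap V_\lambda^+$.

Let $z\in Z$, $u,u'\in T_zZ$ and $\xi,\xi'\in\mathfrak g$. Then $\omega(u,u')=0$. Since $\mu$ vanishes on $Z$, we also have
$$\omega(\xi z,u)=\langle d_z\mu(u),\xi\rangle=0,\qquad\omega(\xi z,\xi'z)=\pm\langle\mu(z),[\xi,\xi']\rangle=0 .$$
So $\omega$ pulls back to zero on $G\times Z$. By generic smoothness, the closure of $GZ$ is isotropic at its generic point. ∎

The remaining two tools concern modules of covariants. Put
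$$\Sigma=\Big\{\sum_ib_i\chi_i\ \Big|\ -1<b_i<0\Big\}.$$
For a character $\nu$ of $T$ put $F_\nu(t)=\sum_at^{|a|}$, where $a$ runs through the elements of $\mathbb N^n$ with $\sum_i a_i\chi_i=\nu$, and $|a|=\sum_i a_i$. The degree of a rational function is the degree of its numerator minus that of its denominator, and $\deg0=-\infty$.

The next estimate is a consequence of Stanley's reciprocity theorem [St]. We include a proof by the generic shift of Beck and Sottile [BSo].

**[D]** *If $V\ne0$ and $\nu\in\Sigma$, then $F_\nu$ is a rational function of degree at most $-n$.*

*Proof:* Let $E=\{x\in\mathbb R^n\mid\sum x_i\chi_i=0\}$ and $C=E\cap\mathbb R^n_{\ge0}$. Since $\Phi=-\Phi$, the cone $C$ contains $(1,\dots,1)$. So it has non-empty interior in $E\neq0$. Subdivide it into rational simplicial cones.

Choose $b\in(-1,0)^n$ with $\sum b_i\chi_i=\nu$. An integral solution $a$ of $\sum a_i\chi_i=\nu$ lies in $\mathbb N^n$ if and only if $a-b\in C$. We may move $b$ in an open subset of $b+E$. So we may assume that none of the countably many points $a-b$ lies on a wall of the subdivision. Then $F_\nu$ is the sum of the contributions of the maximal cones.

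A maximal cone with generators $u_1,\dots,u_k\in\mathbb N^n$ contributes finitely many terms
$$\frac{t^{|a|}}{\prod_l(1-t^{|u_l|})},\qquad\text{where } a-b=\sum_l s_lu_l,\quad 0<s_l<1 .$$
Such a term has degree $|a'|$, where $a'=a-\sum_l u_l$. Since $a'-b\in-C$, we have $a'_i\le b_i<0$. The $a_i'$ are integers, so $|a'|\le-n$. ∎

Now let $R=\mathcal O(V)^G$, with homogeneous maximal ideal $\mathfrak m$. We need the following form of Van den Bergh's theorem ([VdB]; see also [ŠV, Thm. 4.4.3]). Sign conventions play no role here, since $V$ is self-dual.

**3.1. Theorem.** *Assume that some point of $V$ has a closed orbit and a finite isotropy group. Let $U$ be a finite dimensional $G$-module such that $\nu+\sum_{\alpha\in I}\alpha\in\Sigma$ for every weight $\nu$ of $U$ and every subset $I\subseteq\Delta$. Then $(U\otimes\mathcal O(V))^G$ is zero or a maximal Cohen–Macaulay $R$-module.*

We apply it to the invariant part of the Koszul complex of $\mu$,
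$$C_j=(\wedge^j\mathfrak g\otimes\mathcal O(V))^G,\qquad 0\le j\le p .$$
Giving $\mathfrak g$ degree 2 makes $C_\bullet$ a complex of finitely generated graded $R$-modules. We have $H_0(C_\bullet)=\mathcal O(Y)$, and every $H_j(C_\bullet)$ is an $\mathcal O(Y)$-module. Place $C_j$ in cohomological degree $-j$, and let $\mathbf H^k$ be the $k$-th local hypercohomology of $C_\bullet$ with support in $\mathfrak m$.

**[E]** *Let $V\neq0$ be positive. Then $\mathbf H^k=0$ for $k<e$. For every $k$, the graded module $\mathbf H^k$ is zero in all degrees greater than $e-2k$.*

*Proof:* The weights of $V$ span the rational character space, and $\Phi=-\Phi$. So $\Sigma$ is the interior of the polytope $\sum_i[-1,0]\chi_i$, whose support function is $\frac12|\lambda|_V$.

If $\nu$ is a sum of distinct roots, then $\langle\nu,\lambda\rangle\le\frac12|\lambda|_{\mathfrak g}$. If $\nu$ and $\nu'$ are two such sums, positivity gives
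$$\langle\nu+\nu',\lambda\rangle\le|\lambda|_{\mathfrak g}<\tfrac12|\lambda|_V\qquad\text{for all real }\lambda\neq0 .$$
Hence $\nu+\nu'\in\Sigma$. Every weight of $\wedge^j\mathfrak g$ is a sum of distinct roots, possibly the empty sum. By [A] and Theorem 3.1, each $C_j$ is therefore zero or Cohen–Macaulay of dimension $d=n-p$.

By Weyl's character formula, the dimension of the space of invariants in a finite dimensional module is the constant term of its character multiplied by $\prod_{\alpha>0}(1-e^\alpha)$. So the Hilbert series of $C_j$ is $t^{2j}$ times an integral linear combination of series $F_{\nu+\nu'}$, with $\nu,\nu'$ as above. By [D], its degree is at most $2j-n$.

For a graded Cohen–Macaulay module of dimension $d$, the degree of the Hilbert series equals the highest degree in which $H^d_{\mathfrak m}$ is non-zero. Thus $H^i_{\mathfrak m}(C_j)=0$ for $i\ne d$, and $H^d_{\mathfrak m}(C_j)$ vanishes in degrees greater than $2j-n$.

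The spectral sequence with terms $H^i_{\mathfrak m}(C_j)$ has only one non-zero row. Consequently $\mathbf H^k$ is a subquotient of $H^d_{\mathfrak m}(C_{d-k})$. This module is zero if $d-k>p$, that is, if $k<e$. In general it vanishes in degrees greater than $2(d-k)-n=e-2k$. ∎

## 4. Proofs of the main results

We begin with the representations for which the second reduction stops. Call $V$ *terminal* if $M\subseteq\mathcal N$ as sets, that is, if $Y$ has only one point.

**4.1. Lemma.** *Let $G$ be connected, and let $V\ne0$ be positive and terminal. Then $\dim V=2\dim G$ and $\mathcal O(Y)=\mathbb C$.*

*Proof:* The homology modules of $C_\bullet$ are finitely generated and supported at $\mathfrak m$. Hence local hypercohomology equals cohomology, and in particular $\mathbf H^0=\mathcal O(Y)$.

This module is non-zero, so the first assertion of [E] gives $e\le0$. It contains the element $1$, of degree zero, so the second assertion gives $e\ge0$. Thus $e=0$. Applying the second assertion once more, we see that $\mathcal O(Y)$ has no elements of positive degree. ∎

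*Proof of Theorem 2.1:* We use induction on $n$.

The groups $G$ and $G^0$ have the same cocharacters and the same moment map. The reduction for $G$ is the quotient of the reduction for $G^0$ by $G/G^0$. By (S2), it suffices to treat connected groups in each dimension.

If $V=0$, positivity forces $G$ to be trivial. If $V^G\ne0$, write $V=V^G\oplus V'$. Then $V'$ is positive, and $M$ and $Y$ are the products of $V^G$ with the corresponding schemes for $V'$. So the induction hypothesis applies. From now on we assume $V\ne0$ and $V^G=0$.

Let $y\ne0$ be a point of $Y$, and let $Gv\subseteq M$ be the closed orbit above it. Since $v\ne0$ and $G$ is connected, this orbit has positive dimension. The slice $S$ at $v$ therefore has dimension less than $n$. It is a positive representation of $H=G_v$, by [B]. The induction hypothesis and [B] give two conclusions.

1. Near $y$, the scheme $Y$ is a symplectic variety of dimension $\dim S-2\dim H=e$.
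2. At $v$, the scheme $M$ has dimension $(p-\dim H)+(\dim S-\dim H)=n-p$.

The orbit closure of any point of $M\setminus\mathcal N$ contains such a point $v$. By semicontinuity of local dimension,
$$\dim(M\setminus\mathcal N)\le n-p.\tag{4.1}$$

If $V$ is terminal, then $e=0$ by Lemma 4.1. If it is not, then $Y$ is a cone with a point $y\neq0$, so it has positive dimension at $y$. In that case conclusion 1 gives $e>0$. In both cases $n\ge2p$.

Now [C] yields
$$\dim(M\cap\mathcal N)\le n/2\le n-p .$$
Together with (4.1), this shows that the $p$ components of $\mu$ form a regular sequence. They are homogeneous, so $\mu$ is flat. This proves a).

For terminal $V$, part b) is Lemma 4.1. Assume that $V$ is not terminal. Then $e\ge2$, because $e$ is even. The open subset $Y\setminus\{0\}$ is dense in the cone $Y$, so $Y$ has pure dimension $e$.

By a), the Koszul complex is a resolution of $\mathcal O(M)$. Taking invariants is exact, so $C_\bullet$ is a resolution of $\mathcal O(Y)$. Therefore $\mathbf H^k=H^k_{\mathfrak m}(\mathcal O(Y))$. From [E] we conclude that $\mathcal O(Y)$ is Cohen–Macaulay, and that
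$$H^e_{\mathfrak m}(\mathcal O(Y))\ \text{ is concentrated in degrees }\le-e<0.\tag{4.2}$$

By conclusion 1, the scheme $Y$ is normal away from the point $0$, which has codimension at least two. Serre's criterion shows that $Y$ is normal, and in particular reduced. Being a cone, it is connected, and hence irreducible.

Next we use the criterion of Flenner [Fl] and Watanabe [Wa]. It concerns a normal Cohen–Macaulay domain, graded by $\mathbb N$ with degree zero part $\mathbb C$. Such a ring has rational singularities if it has them away from the vertex and its top local cohomology is concentrated in negative degrees. The first condition holds by conclusion 1 and (S1), and the second is (4.2). So $Y$ has rational singularities.

The Poisson bracket is non-degenerate at every smooth point other than $0$. If $0$ is a smooth point, the bracket is non-degenerate there as well, since the degeneracy locus of a bivector is the zero set of its Pfaffian and $e\geq2$. So the smooth locus of $Y$ carries a symplectic form. Its top power trivializes the canonical sheaf. As $Y$ is normal and Cohen–Macaulay, it is Gorenstein. By (S3), it is a symplectic variety. ∎

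*Proof of Corollary 2.2:* By Theorem 2.1 a), the Koszul complex of $\mu$ is a resolution of $\mathcal O(M)$. The graded trace of $k\in K$ on $\mathcal O(M)$ is therefore $\det_{\mathfrak g}(1-t^2k)/\det_V(1-tk)$, where we have used $V\cong V^*$. Averaging over $K$ gives a).

For b), let $\mathfrak g$ act on $\mathcal W(V)$ by right multiplication with $\tilde\rho(\xi)-c(\xi)$. The corresponding Chevalley–Eilenberg complex $\mathcal W(V)\otimes\wedge^\bullet\mathfrak g$ has zeroth homology $\mathcal W(V)/J_c$. Filter it by putting $\mathfrak g$ in degree 2. The associated graded complex is the Koszul complex, whose higher homology vanishes. Hence $\operatorname{gr}(\mathcal W(V)/J_c)=\mathcal O(M)$.

Taking $G$-invariants gives the stated equality. The last assertion follows because $\mathcal O(Y)$ is a Noetherian domain by Theorem 2.1 b). ∎

*Proof of Corollary 2.3:* By [B], the slice at every closed orbit in $\mu^{-1}(0)$ is positive. Theorem 2.1 and [B] show that $\mu^{-1}(0)/\!/G$ is a symplectic variety near each of its points. They also show that $\mu^{-1}(0)$ has codimension $\dim G$ along every closed orbit, and hence everywhere by semicontinuity. Since $X$ and $\mathfrak g^*$ are smooth, $\mu$ is flat along $\mu^{-1}(0)$. ∎
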